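\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\Op{\operatorname{Op}}
\newcommand\eps{\varepsilon}
\newcommand\mm{\mathfrak m}
\newcommand\cW{\mathcal W}
\newcommand\cT{\mathcal T}
\newcommand\cC{\mathcal C}

\title{The high-frequency limit of waves in a fractional medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine where high-frequency acoustic energy goes when the wave speed has a fractional singularity at every point. The speed is $c=e^{-V}$, where $V$ is a time-independent Gaussian field with power spectrum of order
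\[
|\xi|^{-2\alpha-d},\qquad \alpha>1,\quad d\ge3 .
\]
Rays exist in such a medium, but for $\alpha\le2$ the Cauchy--Lipschitz theorem does not apply to them. We prove that the phase-space energy density nevertheless converges, without averaging over the medium and without weakening the disorder. The limit is a Markov semigroup carried by the rays, and ray tracing in a smoothed medium converges to the same semigroup.

There is a transition at $\alpha=3/2$. For $\alpha\ge3/2$ the semigroup is a flow. For $\alpha<3/2$ a continuum of rays leaves almost every point of phase space with the same initial direction, and the wave shares its energy among them according to a unique law.

The proof uses no parametrix. It shows that there is only one way of choosing rays that depends on the medium locally, and that waves make such a choice.
\end{abstract}

\section{Introduction}

Our subject is the high-frequency behavior of the acoustic equation
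\begin{equation}\label{wave}
c^{-2}(x)\,\partial_t^2u-\Delta u=0
\end{equation}
in dimension $d\ge 3$, when $c$ is singular everywhere with a fractional exponent $\alpha$.

\subsection{Motivation}

Demanet and Lafitte \cite{DL} showed that an isolated interface of type $(x_1)_+^\alpha$ reflects a wave of frequency $\omega$ with amplitude of order $\omega^{-\alpha}$. In seismology, fractional behavior is not confined to a few interfaces. The usual model of small-scale heterogeneity is a random field with a power-law spectrum \cite{SFM}. One would like to know what geometric optics becomes in such a medium.

When $c\in C^1$, it is known that the limiting energy travels along solutions of the ray equation. But that equation has only a continuous right-hand side, and may have many solutions with the same initial data. The transport equation then does not say how the energy is divided, or even whether it has a limit. We settle this question for fractional Gaussian media.

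\subsection{Setup}

We work on $\T=(\R/100\mathbb Z)^d$, so that the period exceeds the correlation length. Let $W$ be white noise on $\Sigma=\T\times(0,1]$ with intensity $\lambda^{-d-1}dx\,d\lambda$. Fix $V_0\in C^\infty(\T)$ and a real radial $K\in C_c^\infty(\{|x|<1\})$ with $\int K\neq0$. The medium is
\begin{equation}\label{medium}
c=e^{-V},\qquad V(x)=V_0(x)+\int_\Sigma\lambda^\alpha K\Big(\frac{x-x'}{\lambda}\Big)W(dx',d\lambda),\qquad \alpha>1 .
\end{equation}
Neither $V_0$ nor $K$ is assumed small. The Fourier coefficients of $V$ have positive variances of the form $C|\xi|^{-2\alpha-d}(1+O(|\xi|^{-\infty}))$. By Kakutani's theorem, the law of $V$ is equivalent to that of a periodic fractional Gaussian field and, for $d=3$, to that of a periodic von K\'arm\'an field. Our results therefore apply to these fields too.

Put $S=\T\times S^{d-1}$. A \emph{ray} is a solution $Z=(X,\Theta)$ of
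\begin{equation}\label{ray}
\dot X=c(X)\Theta,\qquad \dot\Theta=-\nabla c(X)+(\Theta\cdot\nabla c(X))\Theta .
\end{equation}

A wave is described by $w=(c^{-1}\partial_tu,\nabla u)$, whose energy density is $|w|^2$. We take forward-going initial data
\begin{equation}\label{data}
w_h=(-i|D|u_h,\nabla u_h),\qquad \|w_h\|_{L^2}=1,\qquad h\to0,
\end{equation}
where $u_h$ does not depend on the medium and has spectrum in $\{R^{-1}\le h|\xi|\le R\}$ for a fixed $R$. For $a\in C^\infty(S)$ write $a(x,D)=a(x,D/|D|)$. We assume that the data have a limiting energy distribution $\nu$ on $S$:
\[
\langle a(x,D)w_h,w_h\rangle\to\int a\,d\nu .
\]
Plane waves, WKB waves and point sources all have such a $\nu$, without atoms. The solution at time $t$ is denoted by $w_h(t)$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $d\ge3$ and $\alpha>1$. For each $z\in S$ there is a probability measure $\mu_z$ on the rays issued from $z$, jointly measurable in $(V,z)$, such that the operators $P_ta(z)=\int a(Z_t)\,d\mu_z$ have the following properties.
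\begin{itemize}
\item[(i)] For all data \eqref{data} such that $\nu$ has no atoms, all $t\ge0$ and all $a\in C^\infty(S)$,
\[
\langle a(x,D)w_h(t),w_h(t)\rangle\longrightarrow\int_SP_ta\,d\nu\qquad\text{in }L^2(\PP)\text{ as }h\to0 .
\]
\item[(ii)] Let $Z^\eps_t(z)$ be the ray of the medium obtained by convolving $V$ with any compactly supported mollifier of width $\eps$. Then $\int a(Z^\eps_t(z))\,d\nu(z)$ has the same limit in $L^2(\PP)$ as $\eps\to0$.
\item[(iii)] Almost surely, $(P_t)$ is a strongly continuous Markov semigroup on $L^2(S,c^{-d}dx\,d\theta)$ and preserves this measure.
\end{itemize}
\end{theorem}

\begin{theorem}\label{branch}
\begin{itemize}
\item[(i)] Let $1<\alpha<3/2$. For each $z$, almost surely, the law of $Z|_{[0,t]}$ under $\mu_z$ has no atoms for any $t>0$. Almost surely, no $P_t$ with $t>0$ is an isometry.
\item[(ii)] Let $\alpha\ge3/2$. Almost surely, $\mu_z$ is a Dirac mass for almost every $z$.
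\end{itemize}
\end{theorem}

Thus, below $3/2$, a reversible equation with fixed coefficients has an irreversible high-frequency limit. The randomness of $\mu_z$ is not uncertainty about the medium. It is present in a single realization.

If $\nu$ has atoms, the proof gives convergence in Theorem \ref{main}(i) only weakly in $L^2(\PP)$. We obtain no rate, and we do not treat $d=2$ or $\alpha\le1$.

\subsection{Standard cases: smooth media and a single interface}

For $\alpha>2$ the medium is $C^2$, the measure $\mu_z$ sits on the unique ray, and Theorem \ref{main} is classical geometric optics. For one interface crossed transversally, the ray is again unique, and by \cite{DL} the reflected energy is of order $\omega^{-2\alpha}$.

A heuristic count, not used in the proofs, explains the exponent $3/2$. One reflector per wavelength returns a total energy $\omega^{1-2\alpha}$, which is negligible. Refraction is not. Over a distance $t$, the fluctuations of size $\lambda$ turn a ray by an angle $\lambda^{\alpha-1/2}t^{1/2}$. They displace it by $\lambda$ when $t=\lambda^{1-2\alpha/3}$. For $\alpha<3/2$ these distances are summable over dyadic $\lambda$, so an arbitrarily small separation becomes macroscopic in finite time.

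\subsection{Related work}

For $C^{1,1}$ coefficients there is a parametrix along the ray flow \cite{Smith}. Below this regularity, singularities carried by a hypersurface are studied in \cite{DUV,GW,DL}. Lions and Paul \cite{LP} derived the Liouville equation for $C^1$ potentials. Burq, Dehman and Le Rousseau \cite{BDL} proved that, for $C^1$ metrics, the support of a limiting measure is a union of geodesics. These results do not select among the geodesics.

The semiclassical limit was identified in \cite{AFFGP} for forces of bounded variation, where an almost everywhere defined flow exists. Such flows exist also for forces in $H^{3/4}$ \cite{CJ}. Where uniqueness fails, the splitting of a wave packet at the cusp of a one-dimensional potential was analyzed in \cite{AP,ED}. We know of no earlier identification of the limit in a medium where rays branch almost everywhere.

The phenomenon in Theorem \ref{branch}(i) is known in turbulence as spontaneous stochasticity. It was found for velocity fields that are white in time \cite{BGK,LR}. Uniqueness thresholds for random H\"older velocity fields are studied in \cite{CHR}, and examples where vanishing noise selects nothing are given in \cite{GGS}. For waves, stochastic descriptions of rays arise in weak-disorder or white-noise scalings \cite{BKR,Fa}, where the law of the medium changes in the limit. Here the medium is fixed.

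Several tools are borrowed. We recenter the medium along the ray, in the spirit of the quasi-Lagrangian frame of \cite{BL}, and then use the coupling of Yamada and Watanabe \cite{YW}. That the overlap of two slightly perturbed waves should be the characteristic function of an action is the dephasing picture of \cite{Va}. We pass from measures to paths by the superposition principle of \cite{AT}.

\section{Definitions and setup}

\subsection{Layers, blocks and frames}

Let $\lambda_n=2^{-n}$, and call $\T\times(\lambda_{n+1},\lambda_n]$ the $n$-th \emph{layer} of $\Sigma$. Let $V_B$ be the part of the integral \eqref{medium} over $B\subset\Sigma$. Let $V^N$ be the smooth medium that keeps only $V_0$ and the layers $n<N$. Fix $1<\gamma<\min(\alpha,2)$.

If $B$ lies in layer $n$, then $\nabla^lV_B(x)$ has variance $O(\lambda_n^{2(\alpha-l)})$. Consider a deterministic family of such sets, with at most $C2^{Cn}$ in layer $n$. Gaussian moment bounds, Sobolev embedding and the Borel--Cantelli lemma give an almost surely finite $M$ such that, throughout the family,
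\begin{equation}\label{bound}
\|\nabla^lV_B\|_\infty\le M\lambda_n^{\gamma-l},\qquad 0\le l\le3 .
\end{equation}
In particular $V^N\to V$ in $C^1$.

A \emph{frame} is a system of Euclidean coordinates $(\zeta,y)\in\R\times\R^{d-1}$ on a ball of radius $20$. We call $\zeta$ the depth. A ray that is a graph $y=Y(\zeta)$, with slope $p=Y'$, satisfies
\begin{equation}\label{graph}
p'=G(p)\nabla V(\zeta,Y),\qquad G(p)(\xi_\zeta,\xi_y)=(1+|p|^2)(\xi_y-\xi_\zeta p).
\end{equation}
The \emph{block} $\beta=(n,j)$ is the part of layer $n$ over this ball where $j\lambda_n\le\zeta<(j+1)\lambda_n$. Put $\zeta_\beta=(j-2)\lambda_n$. Then $V=V_0+\sum V_\beta$ on the ball of radius $10$, and $V_\beta$ vanishes unless $\zeta_\beta+\lambda_n<\zeta<\zeta_\beta+4\lambda_n$.

A constant $\eta\in(0,1/10)$, depending only on $K$ and $d$, is chosen in Section \ref{nocross}. Fix finitely many frames such that every $z\in S$ has, in one of them, position within distance $1$ of the origin, increasing depth, and slope $|p|<\eta$. From now on $M(W)$ is the least constant, at least $1+\|V_0\|_{C^3}$, for which \eqref{bound} holds for all their blocks.

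\subsection{Local selections}

Fix $T>0$. A \emph{path} is a continuous map $(X,\Theta):[0,T]\to S$ such that $X$ is $C^1$ and $\dot X$ is a positive multiple of $\Theta$. Paths carry the uniform topology.

To compute second moments we need tuples $(Z^i)_{i\le q}$ of $q=1$ or $2$ paths. For $q=2$ their initial points in $S$ are assumed distinct, though the initial positions may coincide. The paths are run one after the other. At clock time $s\in[0,qT]$ put $t_1=\min(s,T)$ and $t_2=(s-T)_+$. The \emph{history} $Z_{\le s}$ is $(Z^i|_{[0,t_i]})_{i\le q}$, and its \emph{trace} is $\bigcup_iX^i([0,t_i])$.

A history is \emph{simple} if $X^i(t)=X^j(t')$ occurs in it only when $(i,t)=(j,t')$ or $t=t'=0$. A simple history stays simple for a slightly longer clock time, because the paths are $C^1$ immersions with distinct initial points.

For open $O\subset\T$, let $\cW(O)$ be the completed $\sigma$-field generated by the noise in $\{(x,\lambda):\operatorname{dist}(x,O)<\lambda\}$. It determines $V|_O$.

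\begin{definition}
A \emph{selection} from $(z_i)_{i\le q}$ is a probability measure $\mu^W$, depending measurably on $W$, on tuples of rays of $V$ with these initial points. It is \emph{local} if, for all $s$ and all open $O$, the law of $Z_{\le s}$ under $\mu^W$, restricted to simple histories with trace in $O$, is $\cW(O)$-measurable.
\end{definition}

It suffices to check this for $s/T$ dyadic and for finite unions of rational balls.

\begin{lemma}\label{stop}
Let $\mu^W$ be local. Let $\tau$ be a stopping time of the history such that $Z_{\le\tau}$ is simple and has trace in a fixed closed set $A$. Then the law of $Z_{\le\tau}$ under $\mu^W$ is $\cW(O)$-measurable for every open $O\supset A$.
\end{lemma}

\begin{proof}
Let $\tau_l$ be the first multiple of $2^{-l}T$ after $\tau$, capped at $qT$. For large $l$ the history $Z_{\le\tau_l}$ is simple with trace in $O$. Apply locality on each event $\{\tau_l=s\}$, sum over $s$, and let $l\to\infty$.
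\end{proof}

Random tuples converge \emph{stably} if $\E\,\Phi(W,Z)$ converges for every bounded $\Phi$ that is measurable in $W$ and continuous in $Z$. For fixed $W$, the tuples in the next lemma range over a compact set, so stable limits exist along subsequences.

\begin{lemma}\label{limits}
Every stable limit of the rays of $V^N$, or of a mollification of $V$, from fixed initial points is a local selection. So is every stable limit of local selections carried by simple tuples, with convergent initial points.
\end{lemma}

\begin{proof}
The media converge in $C^1$, so the limit is carried by rays of $V$. Let $\Phi(Z_{\le s})$ be continuous and vanish unless the trace lies in a given compact subset of $O$. Its conditional expectation given $W$ is $\cW(O)$-measurable for all but finitely many terms of the sequence. This property passes to weak limits in $L^2(\PP)$.
\end{proof}

\subsection{First steps and architecture of the proof}

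Everything rests on the following characterization of $\mu_z$.

\begin{theorem}\label{unique}
For every $z\in S$ there is exactly one local selection $\mu_z$ from $z$. For $z_1\ne z_2$, the only local selection from $(z_1,z_2)$ is $\mu_{z_1}\otimes\mu_{z_2}$. These selections are carried by simple tuples.
\end{theorem}

Section \ref{sec-unique} proves this and deduces parts (ii) and (iii) of Theorem \ref{main}. The point is that a local selection meets fresh noise as it advances. That noise can be translated so as to be centered on the ray, and the ray equation then becomes Lipschitz.

Section \ref{sec-wave} shows that waves produce a local selection. Replacing $V$ by $V+hf$ hardly changes the law of the medium, but it multiplies the contribution of each ray by a phase. These phases record where the ray has been.

Sections \ref{sec-branch} and \ref{sec-flow} prove Theorem \ref{branch} by following the separation of two rays.

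\section{Uniqueness of the local selection}\label{sec-unique}

\subsection{Recentering along a tube}

\begin{proposition}\label{tube}
Two local selections from the same initial points agree almost surely on the set of simple tuples.
\end{proposition}

\begin{proof}
Fix a simple tuple $\bar Z$ of $C^2$ curves with these initial points. By the Lindel\"of property, it suffices to prove agreement on a neighborhood of $\bar Z$.

\emph{Step 1: tubes.} Approximate the $i$-th curve by a smooth one and take tubular coordinates $\Lambda_i(\zeta,y)$, with $\Lambda_i(0,0)$ the initial position. For small $\delta>0$ we can arrange that the curve is a graph of slope less than $\delta/2$, and that it ends before the top of a cone
\[
\cT_i=\Lambda_i\{0\le\zeta\le L_i,\ |y|\le\delta\zeta\}
\]
compactly contained in the chart. If $q=2$ and $\delta$ is small, points of $\cT_1$ and $\cT_2$ at depths $\zeta,\zeta'$ are at distance at least $\delta'(\zeta+\zeta')$, for some $\delta'>0$. This holds also when the apexes coincide, since the initial directions then differ.

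Choose $\rho>0$ such that, as long as $Z^i$ stays within $\rho$ of $\bar Z^i$, it is a graph $y=Y(\zeta)$ in $\cT_i$ with slope at most $\delta$. Let $\tau$ be the first clock time at which this distance equals $\rho$, or $qT$ if there is none. We show that the law of $(W,Z_{\le\tau})$ is the same for both selections.

\emph{Step 2: blocks.} For $n\ge n_0$ and $j\ge j_0$, let $\beta=(i,n,j)$ label the infinite slab
\[
\Sigma_\beta=\{(\zeta',y',\lambda):\ j\lambda_n\le\zeta'<(j+1)\lambda_n,\ y'\in\R^{d-1},\ \lambda_{n+1}<\lambda\le\lambda_n\},
\]
and put $\zeta_\beta=(j-j_0)\lambda_n$. Let $R_\beta\subset\Sigma$ consist of the points $(\Lambda_i(\zeta',y'),\lambda)$ with $(\zeta',y',\lambda)\in\Sigma_\beta$ and $\operatorname{dist}(\Lambda_i(\zeta',y'),\cT_i)<\lambda$. For $n_0,j_0$ large the $R_\beta$ are disjoint. Moreover, each lies at distance at least $2\lambda_n$ from the other cone and from the part $\zeta\le\zeta_\beta$ of its own cone.

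Transport $W|_{R_\beta}$ isometrically to the chart, and complete it with independent noise to a white noise $W_\beta$ on $\Sigma_\beta$. Let $W_0$ be the restriction of $W$ to the complement of $\bigcup R_\beta$. Let $V^\flat$ be $V_0$ plus the field generated by $W_0$. With $J_i$ the Jacobian of $\Lambda_i$, define
\begin{multline*}
F_\beta(\zeta,y,b)=\int_{\Sigma_\beta}\lambda^{\alpha-1}\,\nabla K\Big(\frac{\Lambda_i(\zeta,y)-\Lambda_i(\zeta',y+y'-b)}{\lambda}\Big)\\
\times J_i(\zeta',y+y'-b)^{1/2}\,W_\beta(d\zeta',dy',d\lambda).
\end{multline*}
The integrand is taken to be zero outside the chart. On $\cT_i$ we have
\[
\nabla V=\nabla V^\flat+\sum_\beta F_\beta(\zeta,y,y),
\]
the sum being over the blocks of that cone. The field $F_\beta$ vanishes unless $0<\zeta-\zeta_\beta<C\lambda_n$. Translating $W_\beta$ in $y'$ translates $F_\beta$ in $b$.

On the support of the integrand, the $y$-derivative of the argument of $\nabla K$ is $O(1)$ and its $b$-derivative is $O(\lambda^{-1})$. As in \eqref{bound}, there is therefore an almost surely finite $M'$ such that, for bounded $b$,
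\begin{equation}\label{Fbound}
|F_\beta|+|\partial_yF_\beta|\le M'\lambda_n^{\gamma-1},\qquad|\partial_bF_\beta|\le M'\lambda_n^{\gamma-2}.
\end{equation}

\emph{Step 3: recentering.} Put $b_\beta=Y(\zeta_\beta)$ if ray $i$ reaches depth $\zeta_\beta$ by time $\tau$, and $b_\beta=0$ otherwise. Let $\widetilde W_\beta$ be the translate of $W_\beta$ for which $\widetilde F_\beta(\zeta,y,b)=F_\beta(\zeta,y,b+b_\beta)$. We claim that
\begin{equation}\label{samelaw}
(W_0,(\widetilde W_\beta))\text{ has the same law as }(W_0,(W_\beta)).
\end{equation}
Take finitely many blocks, ordered first by $i$ and then by $\zeta_\beta$, and let $\beta$ be the last. All their shifts are functions of the history stopped at $\tau$ or when ray $i$ reaches depth $\zeta_\beta$, whichever comes first. By Lemma \ref{stop} and the separation in Step 2, the conditional law of this history given the noise does not depend on $W_\beta$. So $W_\beta$ is independent of these shifts, $W_0$ and the other blocks, taken together. Its law is translation invariant, so $\widetilde W_\beta$ has the same law and the same independence. Induction proves \eqref{samelaw}.

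\emph{Step 4: the recentered equation is Lipschitz.} By \eqref{samelaw}, we can couple the two selections so that they share $(W_0,\widetilde W)$. The bounds \eqref{Fbound} hold for $\widetilde F_\beta$. Until they are stopped, both first rays satisfy
\begin{align*}
Y'&=A(\zeta,Y,\Theta),\\
\Theta'&=B(\zeta,Y,\Theta)\Big[\nabla V^\flat(\Lambda_1(\zeta,Y))+\sum_\beta\widetilde F_\beta\big(\zeta,Y,Y-Y(\zeta_\beta)\big)\Big],
\end{align*}
with $A,B$ smooth and independent of the medium.

Let $\Delta(\zeta)$ be the supremum up to depth $\zeta$ of the distance between the two solutions $(Y,\Theta)$. Where $\widetilde F_\beta$ is nonzero, the two values of $Y-Y(\zeta_\beta)$ differ by at most $C\lambda_n\Delta$. The two values of $\widetilde F_\beta$ thus differ by at most $CM'\lambda_n^{\gamma-1}\Delta$. Boundedly many blocks of each layer act at a given depth.

For $n\ge n_0$, layer $n$ of $V^\flat$ vanishes on the cone except where $\zeta\le C\lambda_n$. There the two values of $Y$ differ by at most $C\lambda_n\Delta$, so \eqref{bound} gives an estimate of the same form. The remaining part of $V^\flat$ is smooth. Since $\sum\lambda_n^{\gamma-1}<\infty$, we obtain $\Delta(\zeta)\le C'\int_0^\zeta\Delta$ with $C'$ almost surely finite. Hence $\Delta=0$.

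The two media have the same value at the apex and the same gradient along this common curve. So the curve is run at the same speed, and the two rays stop together. The same argument then applies to the second rays. Finally all the shifts agree, hence so do the $W_\beta$ and $W$.
\end{proof}

\subsection{Rays do not cross}\label{nocross}

\begin{proposition}\label{simple}
Every stable limit of the tuples $Z^N$ of rays of $V^N$ from fixed initial points is carried by simple tuples.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction.} In one of the frames, consider a cylinder
\[
\cC=\{\zeta_1\le\zeta\le\zeta_1+L,\ |y-y_1|\le L\}
\]
with rational parameters, contained in the ball of radius $2$. Say that a tuple \emph{crosses} $\cC$ if its initial positions lie outside $\cC$, its first contact with $\cC$ is on the bottom face with $|y-y_1|<\eta L$, and the ray concerned then runs to the top face with $|p|<\eta$. Let $\Gamma$ be the trace up to the first contact. Let $E_r$ be the set of tuples that cross $\cC$, and in which the same ray later comes within distance $r$ of $\Gamma$ without having re-entered the interior of $\cC$.

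A tuple that is not simple has a first clock time $s_*$ at which simplicity fails. A point of the current ray shortly before $s_*$ is visited only once up to $s_*$. Placing a small cylinder around it, we see that the tuple lies in the interior of $E_r$ for all $r$, for some cylinder with $L$ as small as we like. By the portmanteau theorem it suffices to show that, for each $M_0$ and $L\le L_0(M_0)$,
\begin{equation}\label{goal}
\lim_{r\to0}\ \limsup_{N\to\infty}\ \PP\big(Z^N\in E_r,\ M\le M_0\big)=0 .
\end{equation}

\emph{Step 2: steering the ray.} Choose $u_0,u_1\in C_c^\infty((1/4,3/4))$ such that $(\int u_l,\int(1-t)u_l\,dt)$ equals $(1,0)$ for $l=0$ and $(0,1)$ for $l=1$. Let $\chi\in C_c^\infty(\{|y|<3/4\})$ equal $1$ for $|y|\le1/2$. For $\vartheta=(\vartheta_0,\vartheta_1)\in\R^{2(d-1)}$ put
\[
u_\vartheta=\chi\Big(\frac{y-y_1}L\Big)\,(y-y_1)\cdot(\vartheta_0u_0+\vartheta_1u_1)\Big(\frac{\zeta-\zeta_1}L\Big).
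\]
Shift the noise by $g_\vartheta=C\lambda^{-\alpha}u_\vartheta\,1_{\{L/200\le\lambda\le L/100\}}$. For a suitable $C$ and large $N$, this adds to $V^N$ the convolution $\psi_\vartheta$ of $u_\vartheta$ with a radial kernel of mass one. Thus $\psi_\vartheta$ is supported inside $\cC$, and for $|y-y_1|\le L/3$
\[
\psi_\vartheta=(y-y_1)\cdot(\vartheta_0f_0+\vartheta_1f_1)\Big(\frac{\zeta-\zeta_1}L\Big).
\]
Here $f_l$ does not depend on $L$ and has the same two moments as $u_l$.

For $\vartheta$ in a small ball $B_L$, the shift changes $M$ by at most $1$. Let $Z^{N,\vartheta}$ be the rays of $V^N+\psi_\vartheta$, and put $M_1=M_0+1$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{CM}
\PP(Z^N\in E_r,\ M\le M_0)^2\le C_L\,\PP(Z^{N,\vartheta}\in E_r,\ M\le M_1),\qquad\vartheta\in B_L .
\end{equation}

\emph{Step 3: recentering.} Consider the blocks of the frame with $n<N$, $\lambda_n\le L/10$ and $[\zeta_\beta,\zeta_\beta+4\lambda_n]\subset[\zeta_1,\zeta_1+L]$. Let $W_\beta$ be the noise in the part $|y-y_1|\le L/2$ of the block, completed independently to the infinite slab. Let $W_0$ be the rest of $W$. The medium outside the interior of $\cC$, the entrance data and $\Gamma$ are functions of $W_0$, and do not depend on $\vartheta$. On $|y-y_1|\le L/3$, the noise $W_\beta$ generates $V_\beta$, and $V^\flat=V^N-\sum V_\beta$ is a function of $W_0$.

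Translate $W_\beta$ by $Y(\zeta_\beta)$ if $Z^{N,\vartheta}$ has performed a crossing up to depth $\zeta_\beta$, and leave it unchanged otherwise. As before, \eqref{samelaw} holds for each $\vartheta$. During a crossing,
\begin{equation}\label{delay}
p'=G(p)\Big[\nabla V^\flat(\zeta,Y)+\nabla\psi_\vartheta(\zeta,Y)+\sum_\beta\nabla\widetilde V_\beta\big(\zeta,Y-Y(\zeta_\beta)\big)\Big].
\end{equation}
So the exit data $(p,Y)$ are a function $\Xi(\vartheta;W_0,\widetilde W)$, defined when the solution of \eqref{delay} keeps $|p|<\eta$.

Let $A_r$ be the set of exit data, with $|p|\le\eta$, from which the ray of $V^N$ comes within $r$ of $\Gamma$ in time at most $T$ without re-entering the interior of $\cC$. It depends only on $W_0$. On the event on the right of \eqref{CM} we have $\Xi\in A_r$, and also:
\begin{itemize}
\item[(a)] $|\nabla^l\widetilde V_\beta|\le M_1\lambda_n^{\gamma-l}$ for $|y|\le\lambda_n$ and $l\le2$;
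\item[(b)] on $|y-y_1|\le L/3$, $|\nabla V^\flat|\le CM_1$ and $\int_{\zeta_1}^{\zeta_1+L}\sup_y|\nabla^2V^\flat|\,d\zeta\le CM_1$;
\item[(c)] $|A_r|\le C(M_1,L)\,r^{d-2}$.
\end{itemize}
Property (a) is \eqref{bound}. For (b), a layer with $\lambda_n\le L/10$ contributes to $V^\flat$ only within $C\lambda_n$ of the two faces. The integral is thus at most $CM_1(\sum_n\lambda_n^{\gamma-1}+L\sum_{\lambda_n>L/10}\lambda_n^{\gamma-2})$.

For (c), the flow of $V^N$ preserves $e^{dV^N}dx\,d\theta$. The flow-out of $A_r$ during a short time has measure at least $C^{-1}|A_r|$. The trajectory of each of its points spends, during $[-1,T+1]$, a time at least $r/C$ in the $2r$-neighborhood of $\Gamma$. That neighborhood has volume $O(r^{d-1})$, which gives (c).

\emph{Step 4: the exit map expands.} Fix $(W_0,\widetilde W)$ satisfying (a)--(c). Subtract \eqref{delay} for two values of $\vartheta$ at which $\Xi$ is defined, and write $\delta$ for differences. Since $|p|<\eta$ and $|Y-y_1|<2\eta L$,
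\[
\delta p'=\delta\vartheta_0f_0+\delta\vartheta_1f_1+O(\eta^2|\delta\vartheta|)+\mathcal E,\qquad\int|\mathcal E|\,d\zeta\le C(M_1)L\sup|\delta p| .
\]
The bound on $\mathcal E$ uses (a) as in Step 4 of Proposition \ref{tube}, together with (b), $|\nabla^2\psi_\vartheta|\le C/L$ and $|\delta Y|\le L\sup|\delta p|$. For small $L$ we get $\sup|\delta p|\le CL|\delta\vartheta|$. Integrating once and twice, we find at the top face
\[
\big(\delta p/L,\ \delta Y/L^2\big)=\delta\vartheta+O\big(\eta^2+C(M_1)L\big)|\delta\vartheta| .
\]
Choose $\eta$, and then $L_0$, so that the error is at most $|\delta\vartheta|/2$. Then $\Xi$ has a Lipschitz inverse, and $|\{\vartheta:\Xi\in A_r\}|\le C_L|A_r|$.

The law of $(W_0,\widetilde W)$ does not depend on $\vartheta$. Averaging \eqref{CM} over $B_L$ therefore bounds its left side by $C(M_1,L)r^{d-2}$. This proves \eqref{goal}, because $d\ge3$.
\end{proof}

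\subsection{The semigroup}

\begin{proof}[Proof of Theorem \ref{unique}]
By Lemma \ref{limits} and Proposition \ref{simple}, there is a local selection carried by simple tuples. By Proposition \ref{tube}, any other local selection agrees with it on a set where it has mass one. The two are therefore equal. Finally, $\mu_{z_1}\otimes\mu_{z_2}$ is local, since each path of a simple history is simple.
\end{proof}

By Lemma \ref{limits} and uniqueness, $\mu_z$ is the stable limit of the rays of $V^N$ and of the mollified media. So it is a function of $V$, and it is consistent as $T$ increases. For the same reason $z\mapsto\mu_z$ is continuous for stable convergence. We fix a jointly measurable version.

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
Put $I_\eps=\int a(Z^\eps_t)\,d\nu$ and $I=\int P_ta\,d\nu$, with $a$ real. The case $q=1$ gives $I_\eps\rightharpoonup I$ in $L^2(\PP)$. Since $\nu\otimes\nu$ does not charge the diagonal, the case $q=2$ gives $\E I_\eps^2\to\E I^2$. This proves (ii).

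The invariance of $c^{-d}dx\,d\theta$ passes to the limit from the smooth flows. Now follow $\mu_z$ up to time $t$ and continue with $\mu_{Z_t}$. By invariance, for almost every $z$ the law of $(W,Z_t)$ gives no mass to a prescribed null set of $\PP\otimes dz$. The concatenation is thus well defined. It is local, because both pieces of a simple path in $O$ are simple paths in $O$. By uniqueness it equals $\mu_z$. This is the Markov property, and it gives $P_{t+t'}=P_tP_{t'}$ almost surely for rational times. For continuous $a$, the function $P_ta$ is uniformly continuous in $t$, which gives all times and strong continuity.
\end{proof}

\section{The limit of the wave energy}\label{sec-wave}

\subsection{Perturbed waves}

For real $f\in C^\infty(\T)$, let $w^f(t)$ be the wave with data $w_h$ in the medium $V+hf$. It solves $ih\partial_tw^f=H_fw^f$ with the self-adjoint operator
\[
H_f=-\begin{pmatrix}0&c_f\,hD^{\top}\\ hD\,c_f&0\end{pmatrix},\qquad c_f=ce^{-hf}.
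\]
Let $\Pi(\xi)$ be the orthogonal projection onto $(1,-\xi/|\xi|)$. Put $\omega(x,\xi)=c(x)|\xi|$, $\Op(a)=a(x,hD)$, and $\{\omega,a\}=\nabla_\xi\omega\cdot\nabla_xa-\nabla_x\omega\cdot\nabla_\xi a$. The following deterministic lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{calc}
Fix $V\in C^1$. As $h\to0$, uniformly for $0\le t\le T$:
\begin{itemize}
\item[(i)] $w^f=\Op(\chi\Pi)w^f+o(1)$ in $L^2$, where $\chi\in C_c^\infty(\R^d\setminus0)$ depends only on $R$ and $\|V\|_\infty$.
\item[(ii)] For scalar $a\in C_c^\infty(\T\times(\R^d\setminus0))$,
\[
\frac d{dt}\langle\Op(a)w^f,w^{f'}\rangle=\big\langle\Op\big(\{\omega,a\}+i\omega(f-f')a\big)w^f,w^{f'}\big\rangle+o(1).
\]
This remains true if either wave is computed in another medium that agrees with $V$ near the $x$-support of $a$.
\item[(iii)] $\|w^f-w^{f'}\|\le C(V)\|f-f'\|_\infty+o(1)$.
\end{itemize}
\end{lemma}

\subsection{The action measure}

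Fix a sequence $(\varphi_j)$ of smooth functions, dense in $C(\T)$. Require that, for every finite union $O_1$ of rational balls, it contain a nonnegative function with zero set $\overline{O_1}$. For a finitely supported real sequence $r$, put $f_r=\sum r_j\varphi_j$ and
\[
\Psi^r(s)=\bigotimes_{i\le q}w^{f_r}(t_i(s)).
\]

\begin{proposition}\label{action}
Every sequence $h\to0$ has a subsequence for which there are random probability measures $\kappa_s$ on $(T^*\T)^q\times\R^{\mathbb N}$ with
\begin{equation}\label{char}
\langle\Op(a)\Psi^r(s),\Psi^{r'}(s)\rangle\rightharpoonup\int a(x,\xi)\,e^{i(r-r')\cdot\mm}\,d\kappa_s(x,\xi,\mm)
\end{equation}
weakly in $L^2(\PP)$, for all $s,r,r'$ and all test symbols $a$. They solve the continuity equation for the vector field
\begin{equation}\label{field}
\dot x^i=\nabla_\xi\omega(x^i,\xi^i),\qquad\dot\xi^i=-\nabla_x\omega(x^i,\xi^i),\qquad\dot\mm_j=\omega(x^i,\xi^i)\,\varphi_j(x^i).
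\end{equation}
Here $i=1$ for $s<T$ and $i=2$ for $s>T$, and the other variables are at rest. Initially $\mm=0$ and the $(x^i,\xi^i/|\xi^i|)$ have law $\nu^{\otimes q}$.
\end{proposition}

\begin{proof}
Call the left side of \eqref{char} $I_h(a,s;r,r')$. It is bounded. Extract weak limits $I$ for a countable dense set of parameters. By Lemma \ref{calc}, the convergence extends to all parameters, and $I$ has a version that is almost surely continuous in them.

The key fact is that $I$ depends only on $r-r'$. The Fourier variances of $V$ are bounded below by a power of $1+|\xi|$. So each $f_{r''}$ is the field generated by some square-integrable function $g$ on $\Sigma$. The data do not depend on the medium, and therefore
\[
I_h(a,s;r+r'',r'+r'')(W)=I_h(a,s;r,r')(W+hg).
\]
For bounded $\Phi$, the Cameron--Martin formula gives
\[
\E[\Phi(W)I_h(W+hg)]=\E[\Phi(W-hg)\rho_h(W)I_h(W)],
\]
where $\rho_h$ is the density of the shift. Since $\Phi(W-hg)\rho_h\to\Phi$ in $L^1(\PP)$, the two weak limits coincide.

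For $a\ge0$, G{\aa}rding's inequality applied to linear combinations of the $\Psi^r$ shows that $r\mapsto I(a,s;r,0)$ is positive definite. It is continuous in $r$ and linear in $a$. The theorems of Bochner, Riesz and Kolmogorov give a measure $\kappa_s$ satisfying \eqref{char}. By Lemma \ref{calc}(i) it has mass one, and the $\xi^i$ lie in a compact annulus depending on $\|V\|_\infty$.

Formula \eqref{char} extends to symbols that depend on $V$ and are only continuous in $x$, by uniform approximation on events where $\|V\|_{C^1}$ is bounded. Apply Lemma \ref{calc}(ii) to the moving factor, integrate in $s$, and pass to the limit. This gives the continuity equation for the test functions $a\,e^{ir\cdot\mm}$, hence for all smooth bounded cylindrical ones. Finally, $\Psi^r(0)$ does not depend on $r$, which gives the initial condition.
\end{proof}

We use the following superposition principle \cite[Theorem 7.1]{AT}. Let a weakly continuous family of probability measures on $\R^{\mathbb N}$ solve the continuity equation, tested on cylindrical functions, for a Borel vector field each of whose components is integrable in space and time. Then it is the family of marginals of a probability measure on integral curves of that field.

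Apply this to $\PP(dW)\kappa_s$. We embed $\T$ in a Euclidean space and regard $W$ as a sequence of additional coordinates at rest. The components of \eqref{field} are integrable by Fernique's theorem. Conditioning on $W$ gives a measure $\mu^W$ on integral curves.

Along these curves $\omega_i=\omega(x^i,\xi^i)$ is a positive constant, and $(x^i,\xi^i/|\xi^i|)$ is a ray. Moreover $\mm_j=\int\varphi_j\,d\mm$ for the \emph{action measure}
\begin{equation}\label{actionm}
\mm=\sum_{i\le q}\omega_i\int_0^{t_i}\delta_{X^i(t)}\,dt ,
\end{equation}
which we identify with the sequence $(\mm_j)$.

\subsection{Locality}

\begin{proposition}\label{local}
For $\nu^{\otimes q}$-almost every choice of initial points, $\mu^W$ conditioned on these points is a local selection.
\end{proposition}

\begin{proof}
Let $O$ be open, and let $O_1$ be a finite union of rational balls with $\overline{O_1}\subset O$. Let $\varphi\ge0$ be a member of $(\varphi_j)$ with zero set $\overline{O_1}$. Let $W'$ share with $W$ the noise that generates $\cW(O)$, and be an independent copy elsewhere. Then $V'=V$ on $O$. Primes will refer to $W'$.

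\emph{Step 1: $\kappa_s=\kappa_s'$ on $\mathcal N=\{\int\varphi\,d\mm=0\}$.} The simultaneous shift $(W+hg,W'+hg)$ is a Cameron--Martin shift of the pair. Along a further subsequence, the construction of Proposition \ref{action} therefore applies to all linear combinations of $\Psi^r$ and $\Psi'^r$. It yields positive measures that depend quadratically on the coefficients. If $\kappa^-_s$ is the measure for $\Psi^r-\Psi'^r$, then for every Borel set $B$
\begin{equation}\label{triangle}
\big|\kappa_s(B)^{1/2}-\kappa_s'(B)^{1/2}\big|^2\le\kappa^-_s(B)\le2\kappa_s(B)+2\kappa'_s(B).
\end{equation}
We have $\kappa_0^-=0$. By the last assertion of Lemma \ref{calc}(ii), $\kappa^-_s$ solves the continuity equation for test functions supported where the moving position lies in $O$.

Take $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{O_1}$. Test with $\chi(x^1)e^{-N\int\varphi\,d\mm}$. The derivative in $\mm$ contributes a nonpositive term, so for $0<s\le T$
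\[
\int\chi(x^1)e^{-N\int\varphi\,d\mm}d\kappa^-_s\le C(V)\int_0^s\!\!\int|\nabla\chi(x^1)|\,e^{-N\int\varphi\,d\mm}\,d\kappa_{s'}^-\,ds'.
\]
By \eqref{actionm} and \eqref{triangle}, $x^1\in\overline{O_1}$ almost everywhere on $\mathcal N$ at positive times. Letting $N\to\infty$ gives $\kappa_s^-(\mathcal N)=0$. For $s>T$, repeat the argument with $\chi(x^2)$, starting from $\kappa^-_T(\mathcal N)=0$. Now \eqref{triangle} proves the claim.

\emph{Step 2: the state $(x,\xi,\mm)$ determines a simple history.} For a simple history, $\operatorname{supp}\mm$ is an arc or two disjoint arcs, and each $x^i$ with $t_i>0$ is an endpoint. Consider any history of rays with the same state at the same clock time. Its $i$-th ray is a locally injective curve in one of these arcs, hence is monotone along it. It ends at $x^i$, moves at speed $c$, and lasts a time $t_i$. So it coincides with the $i$-th ray of the given history. The lengths $|\xi^i|$ along the rays are fixed by $\omega_i$.

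\emph{Step 3: conclusion.} Let $\mathcal K$ be a compact set of simple histories of rays of $V$, lifted to $T^*\T$, with trace in $\overline{O_1}$. Its set of final states is a compact subset $B$ of $\mathcal N$. A history with state in $B$ has trace in $\overline{O_1}$, where $V=V'$. Steps 1 and 2 give
\[
\mu^W(\mathcal K)=\kappa_s(B)=\kappa_s'(B)=\mu^{W'}(\mathcal K).
\]
So the law of the simple histories in $\overline{O_1}$ is almost surely unchanged by the resampling, which means that it is $\cW(O)$-measurable. Let $O_1$ increase to $O$.

The initial points have law $\nu^{\otimes q}$, independently of $W$. They are distinct, since $\nu$ has no atoms. Locality consists of countably many conditions, so it survives conditioning on almost every value of these points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Take $T=t>0$ and $a$ real, and put $I_h=\langle a(x,D)w_h(t),w_h(t)\rangle$. Then $\operatorname{Im}I_h\to0$. By Proposition \ref{local} and Theorem \ref{unique}, the rays under $\mu^W$ have law $(\int\mu_z\,d\nu)^{\otimes q}$. Use \eqref{char} with $r=r'=0$ and $s=qT$, together with Lemma \ref{calc}(i). Along a subsequence of any given sequence,
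\[
I_h^q\rightharpoonup\Big(\int P_ta\,d\nu\Big)^q,\qquad q=1,2 .
\]
These two limits imply convergence in $L^2(\PP)$.
\end{proof}

\section{Branching for $\alpha<3/2$}\label{sec-branch}

\subsection{The separation of two rays}

In this subsection $\alpha>1$ is arbitrary. Work in a frame adapted to $z$, in which $z$ has depth $\zeta_0$. Let $z'$ have the same position as $z$ and a nearby or equal direction. Given $W$, take independent rays with laws $\mu_z$ and $\mu_{z'}$.

Let $\PP_0$ be the law conditioned on the event that the blocks of this frame satisfy \eqref{bound} with a large constant $M_0$. Under $\PP_0$ the blocks remain independent and symmetric. For some $\ell=\ell(M_0)>0$, both rays are graphs over $[\zeta_0,\zeta_0+\ell]$ with slopes at most $1$, inside the ball of radius $2$. Call them $Y$ and $Y-y$, and put $p=Y'$ and $v=y'$. Constants below may depend on $M_0$.

Let $\mathcal F_\zeta$ be generated by the two rays up to depth $\zeta$ and the blocks with $\zeta_\beta\le\zeta$. By Lemma \ref{stop}, the block $\beta$ is independent of the rays up to depth $\zeta_\beta$ and the other blocks, taken together. With stars denoting values at $\zeta_\beta$, put $Y_\beta(\zeta)=Y_*+(\zeta-\zeta_\beta)p_*$ and
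\[
D_\beta=G(p_*)\int_\R\big[\nabla V_\beta(\zeta,Y_\beta)-\nabla V_\beta(\zeta,Y_\beta-y_*)\big]d\zeta,\qquad N(\zeta)=\sum_{\zeta_0<\zeta_\beta\le\zeta}D_\beta .
\]
By symmetry of the blocks, the $D_\beta$ are martingale differences.

Without the conditioning, Plancherel's formula gives $D_\beta$ the covariance $\lambda_nQ_n(p_*,y_*)$, where, with $\xi=(-p\cdot\xi',\xi')$,
\[
Q_n(p,y)=\int_{\R^{d-1}}|1-e^{i\xi'\cdot y}|^2\,(G(p)\xi)^{\otimes2}\int_{\lambda_{n+1}}^{\lambda_n}\lambda^{2\alpha+d}|\widehat K(\lambda\xi)|^2\,\frac{d\lambda}\lambda\ \frac{d\xi'}{(2\pi)^{d-1}} .
\]
In particular,
\begin{equation}\label{Qn}
|Q_n(p,y)|\le Cq_n(y),\qquad q_n(y)=\lambda_n^{2\alpha-1}\min(1,|y|^2/\lambda_n^2).
\end{equation}
A block of layer $n$ violates \eqref{bound} with probability tending to zero as $n\to\infty$. By the Gaussian fourth moment bound, the conditional covariance of $D_\beta$ under $\PP_0$ is therefore
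\begin{equation}\label{cov}
\lambda_n\big(Q_n(p_*,y_*)+O(\eps_nq_n(y_*))\big),\qquad\eps_n\to0 .
\end{equation}
So $N$ is a square-integrable martingale.

\begin{lemma}\label{mart}
The jumps of $N$ are at most $C|y|$. For $\zeta_0\le\zeta_1<\zeta_2\le\zeta_0+\ell$,
\[
\Big|\,[v-N]_{\zeta_1}^{\zeta_2}\Big|\le C\sup_{[\zeta_1,\zeta_2]}|y|+C(\zeta_2-\zeta_1)\sup_{[\zeta_1,\zeta_2]}|v| .
\]
\end{lemma}

\begin{proof}
By \eqref{bound}, $|D_\beta|\le C\lambda_n^{\gamma-1}|y_*|$, which gives the bound on the jumps. Subtract the two equations \eqref{graph}. The terms coming from $V_0$ and from $G(p)-G(p-v)$ satisfy the stated estimate. Each layer has boundedly many blocks that straddle $\zeta_1$ or $\zeta_2$. They contribute at most $C\lambda_n^{\gamma-1}\sup|y|$, both to $v$ and to $N$.

For any other block, pass from its true contribution to $D_\beta$ in three steps. Replacing $y$ by $y_*$ costs $C\lambda_n^{\gamma}\sup|v|$. Since $p'$ is bounded, $|Y-Y_\beta|\le C\lambda_n^2$, so replacing $Y$ by $Y_\beta$ costs $C\lambda_n^\gamma|y_*|$ by the case $l=3$ of \eqref{bound}. Replacing $G(p)$ by $G(p_*)$ costs the same. There are at most $(\zeta_2-\zeta_1)/\lambda_n$ such blocks in layer $n$, and $\sum\lambda_n^{\gamma-1}<\infty$.
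\end{proof}

\subsection{Doubling the separation}

Now let $\alpha<3/2$. A change of variables shows that
\begin{equation}\label{Qlim}
r^{1-2\alpha}\sum_nQ_n(p,ry)\to Q(p,y)=C\int|1-e^{i\xi'\cdot y}|^2(G(p)\xi)^{\otimes2}|\xi|^{-2\alpha-d}d\xi'
\end{equation}
as $r\to0$, locally uniformly. The integral converges at $\xi'=0$ precisely because $\alpha<3/2$. The matrix $Q(p,\cdot)$ is homogeneous of degree $2\alpha-1$ and smooth away from $0$. It is positive definite there, since $\xi'\mapsto G(p)\xi$ is invertible.

Define the \emph{size} of the separation by
\[
\rho=|y|^{1/(k+1)}+|v|^{1/k},\qquad k=\frac{2\alpha}{3-2\alpha}.
\]
The exponent is chosen so that $1+(k+1)(2\alpha-1)=2k$.

\begin{lemma}\label{double}
There are $\eps,T_0,\rho_0>0$, independent of $z'$ and with $T_0\rho_0\le\ell/8$, such that the following holds. Let $\zeta_*\le\zeta_0+3\ell/4$ be a stopping depth with $\varrho=\rho(\zeta_*)\in(0,\rho_0]$. With conditional probability at least $3/4$, the size reaches $2\varrho$ before depth $\zeta_*+T_0\varrho$ and before falling to $\eps\varrho$.
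\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eps\to0$, $T_0\to\infty$ and $T_0\rho_0\to0$. Condition on $\mathcal F_{\zeta_*}$ and consider
\[
\big(\varrho^{-k-1}y(\zeta_*+\varrho t),\ \varrho^{-k}v(\zeta_*+\varrho t)\big),
\]
stopped when its size reaches $3$. We may assume that its initial value, which has size $1$, converges, and that $p(\zeta_*)\to\bar p$.

By Lemma \ref{mart}, on bounded intervals of $t$ the second component is within $O(\varrho)$ of a martingale with jumps $O(\varrho)$. To compute the bracket of this martingale, put $r=\varrho^{k+1}$ and fix a large $A$. The layers with $\lambda_n/r\in[1/A,A]$ have mesh $\lambda_n\ll\varrho$, so \eqref{cov} gives Riemann sums for them. By \eqref{Qn}, the other layers contribute at most $Ct(A^{1-2\alpha}+A^{2\alpha-3})+C\varrho^2$. By \eqref{Qlim}, the bracket therefore differs from $\int_0^tQ(\bar p,y)\,dt$, written in the rescaled variables, by a quantity tending to zero.

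The standard limit theorems for martingales with vanishing jumps \cite[Chapters VI and IX]{JS} give tightness. They also show that every limit solves
\begin{equation}\label{sde}
dy=v\,dt,\qquad dv=Q(\bar p,y)^{1/2}dB
\end{equation}
until its size reaches $5/2$. By Lemma \ref{diff} in Appendix \ref{appB}, the limit almost surely exceeds size $2$ without first visiting $0$. So, for some fixed $\eps$ and $T_0$, the open set of paths that exceed size $2$ before time $T_0$ while staying above $\eps$ has limiting probability greater than $3/4$. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{branch}(i)]
First let $z'\ne z$. By Theorem \ref{unique} the two rays do not meet again, so $\rho$ never vanishes. Fix $\rho_1\le\rho_0$, and let $\tau$ be the first depth at which $\rho\ge\rho_1$. Put $I_j=[2^{-j}\rho_1,2^{1-j}\rho_1]$ for $j\ge1$.

Fix $j$. Before $\min(\tau,\zeta_0+\ell/2)$, start a trial whenever $\rho\in I_j$ and no trial is running. A trial consists of successive attempts to double the size as in Lemma \ref{double}. It ends at the first failure or at $\tau$. It reaches $\tau$ with conditional probability at least $(3/4)^j$, so the expected number of trials is at most $(4/3)^j$.

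An attempt started at size $\varrho$ lasts at most $T_0\varrho$, and can visit $I_j$ only if $\eps\varrho\le2^{1-j}\rho_1$. One trial therefore spends a depth at most $4T_0\eps^{-1}2^{-j}\rho_1$ in $I_j$. Summing over $j$,
\[
\E_0\min(\tau-\zeta_0,\ell/2)\le C\rho_1\sum_j(2/3)^j .
\]
For $0<\delta<\ell/2$ it follows that
\begin{equation}\label{escape}
\PP_0\Big(\sup_{[\zeta_0,\zeta_0+\delta]}\rho<\rho_1\Big)\le C\rho_1/\delta ,
\end{equation}
uniformly in $z'$.

As $z'\to z$, $\mu_{z'}$ converges stably to $\mu_z$. Since $\mu_z$ is a fixed function of $W$, the product $\mu_z\otimes\mu_{z'}$ converges stably to $\mu_z\otimes\mu_z$. The event in \eqref{escape} is open, so the bound holds for $z'=z$. Let $\rho_1\to0$. Two independent samples of $\mu_z$ then almost surely differ on every initial interval. As $M_0$ is arbitrary, this proves the absence of atoms.

If $P_t$ were an isometry, so would be $P_{t'}$ for all $t'\le t$, by the semigroup property. By invariance of the measure, $(P_{t'}a)^2=P_{t'}(a^2)$ almost everywhere for real $a$. Then $Z_{t'}$ would be deterministic under $\mu_z$ for almost every $z$ and all rational $t'\le t$, a contradiction.
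\end{proof}

\section{The case $\alpha\ge3/2$}\label{sec-flow}

\begin{proof}[Proof of Theorem \ref{branch}(ii)]
Take $z'=z$ in Section \ref{sec-branch}. Let $\bar y(\zeta)$ and $\bar v(\zeta)$ be the suprema of $|y|$ and $|v|$ up to depth $\zeta$, so that $\bar y\le\ell\bar v$. For small $\ell$, Lemma \ref{mart} gives $\bar v\le2\sup|N|$.

Since $\alpha\ge3/2$, we have $\sum_nq_n(y)\le C\Omega(|y|^2)$, where $\Omega(u)=u\log(e+1/u)$ is increasing and concave. Apply Doob's inequality and \eqref{cov}. In each layer, compare the sum over blocks with an integral, keeping the last block apart. This gives
\[
\E_0\bar v(\zeta)^2\le C\int_{\zeta_0}^\zeta\E_0\,\Omega(\bar y^2)\,d\zeta'+C\,\E_0\bar y(\zeta)^2 .
\]
For small $\ell$ the last term is absorbed on the left. By Jensen's inequality, $u=\E_0\bar v^2$ satisfies $u\le C\int\Omega(u)$. Osgood's lemma gives $u=0$.

Thus, on $\{M\le M_0\}$, the measure $\mu_z$ is almost surely a Dirac mass on a time interval depending only on $M_0$. Fubini's theorem, the Markov property and the invariance of $c^{-d}dx\,d\theta$ extend this to all times for almost every $z$.
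\end{proof}

\appendix

\section{Proof of Lemma \ref{calc}}\label{appA}

Consider symbols $b$ that are continuous in $x$, with values in smooth functions of $\xi$ supported in a fixed ball. The kernel of $\Op(b)$ is bounded by the periodization of $C_Nh^{-d}\langle(x-x')/h\rangle^{-N}$. By approximation with smooth symbols, $b\mapsto\Op(b)$ respects products and adjoints up to $o(1)$ in norm, and $\limsup\|\Op(b)\|\le\sup|b|$. Taylor's formula in the kernel gives, for $c\in C^1$,
\begin{equation}\label{comm}
\tfrac ih[\Op(b),c]=\Op(\nabla_\xi b\cdot\nabla c)+o(1).
\end{equation}

Let $\sigma(\xi)=-\left(\begin{smallmatrix}0&\xi^\top\\ \xi&0\end{smallmatrix}\right)$. Its only positive eigenvalue is $|\xi|$, with eigenprojection $\Pi$. We have
\[
H_f=c_f\,\sigma(hD)+hB_1=\sigma(hD)\,c_f+hB_2,
\]
where $B_1,B_2$ are matrices linear in $\nabla c_f$, and $B_1-B_2=-i\nabla_\xi\sigma\cdot\nabla c_f$.

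\emph{Proof of (i).} For nonreal $E$ and $\chi\in C_c^\infty(\R^d)$,
\[
(H_f-E)\Op(\chi(c\sigma-E)^{-1})=\chi(hD)+o(1).
\]
Linear combinations of the functions $(\cdot-E)^{-1}$ are dense in $C_0(\R)$. Hence $F(H_f)\chi(hD)=\Op(\chi F(c\sigma))+o(1)$ for $F\in C_c^\infty((0,\infty))$.

On the range of $F(H_f)$ the last $d$ components form a gradient, and for such vectors
\begin{equation}\label{ell}
\|h\nabla w\|\le C(\|H_fw\|+\|w\|).
\end{equation}
So the cutoff can be removed by dilating it, and $F(H_f)=\Op(F(\omega)\Pi)+o(1)$. Take $F=1$ on the values of $\omega$ over $\{R^{-1}\le|\xi|\le R\}$. The data satisfy $w_h=\Pi(hD)w_h$, so $F(H_f)w_h=w_h+o(1)$. This relation is preserved by the evolution, and (i) follows.

\emph{Proof of (ii).} The derivative equals $\langle\frac ih(H_{f'}\Op(a)-\Op(a)H_f)w^f,w^{f'}\rangle$. Use the first form of the operator on the left and the second on the right, and apply \eqref{comm} to $a\sigma$. The terms containing $B_1-B_2$ and $\nabla_\xi\sigma\cdot\nabla c$ cancel, leaving
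\[
\tfrac ih(H_{f'}\Op(a)-\Op(a)H_f)=\Op\big(c\,\nabla_\xi\sigma\cdot\nabla_xa-\sigma\,\nabla_\xi a\cdot\nabla c+i(f-f')ac\sigma\big)+o(1).
\]
Now insert $\Pi$ on both sides by (i), and use $\Pi\sigma\Pi=|\xi|\Pi$ and $\Pi\nabla_\xi\sigma\,\Pi=(\xi/|\xi|)\Pi$. Changing the medium away from the $x$-support of $a$ leaves $H_{f'}\Op(a)$ unchanged and changes $\Op(a)H_f$ by $O(h^\infty)$.

\emph{Proof of (iii).} By \eqref{ell} and conservation of $\|H_{f'}w^{f'}\|$, the norm $\|h\nabla w^{f'}\|$ is bounded. Hence $h^{-1}\|(H_f-H_{f'})w^{f'}\|\le C\|f-f'\|_\infty+o(1)$, and Duhamel's formula concludes. \qed

\section{Properties of the limiting diffusion}\label{appB}

\begin{lemma}\label{diff}
Let $d\ge3$ and $1<\alpha<3/2$. A solution of \eqref{sde} started at $(y,v)\ne0$ is almost surely unbounded and satisfies $y(t)\ne0$ for all $t>0$.
\end{lemma}

\begin{proof}
The coefficients grow sublinearly, so there is no explosion. On $\{y\ne0\}$ they are smooth, the It\^o and Stratonovich forms agree, and all the vector fields are divergence free. Until the time $\tau$ at which $y$ hits $0$, the solution is thus given by a volume-preserving stochastic flow. Writing $e$ for the starting point,
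\begin{equation}\label{sub}
\int\PP_e\big((y,v)(t)\in A,\ t<\tau\big)\,de\le|A| .
\end{equation}

Let $A_\eps=\{|y|\le\eps,\ |v|\le R\}$, which has volume $C\eps^{d-1}$. A path that starts with $|y|>\eps$ and hits $y=0$ before time $R$, while $|v|\le R$, first spends a time at least $\eps/R$ in $A_\eps$. By \eqref{sub}, such paths have total measure $O(\eps^{d-2})$. Hence $\tau=\infty$ almost surely, for almost every $e$.

If a path is bounded, the local martingale $v$ has finite bracket, so $\int_0^\infty|y|^{2\alpha-1}dt<\infty$. As $y$ is then Lipschitz, $y(t)\to0$. The path eventually stays in $A_\eps$, for some $R$ and every $\eps$. Fatou's lemma and \eqref{sub} show that these paths also have measure zero. This proves the lemma for almost every $e$.

Now fix any $e$ with $y\ne0$. Near $e$, the diffusion fields and their brackets with $\partial_t+v\cdot\nabla_y$ span $\R^{2(d-1)}$. By H\"ormander's theorem, the process killed on leaving a small ball around $e$ has a density at each time $t>0$. By the Markov property, the conclusion fails with probability at most that of leaving the ball before time $t$. Let $t\to0$.

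Finally, if $y(0)=0$, then $v(0)\ne0$ and $y(t)\neq0$ for small $t>0$. Apply the previous case at the rational times at which $y\neq0$.
\end{proof}

\end{document}
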